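# Boundary dynamical Weyl groups and archimedean Ichino–Ikeda periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove rank one functional equations for a Gan–Gross–Prasad pair, analogous to Bodish–Kalmykov's boundary dynamical Weyl group for split symmetric pairs. We use them to evaluate the archimedean Ichino–Ikeda period of spherical vectors for orthogonal and unitary groups of every rank and signature. The period is a constant multiple of the expected ratio of $L$-factors. We also obtain a Selberg-type integral over compact groups and a branching formula for spherical functions.

## 1. Introduction

The Ichino–Ikeda formula [II], [Ha] concerns quadratic or Hermitian spaces $W\subset V$ with $\dim V=\dim W+1$, and a tempered cuspidal representation $\pi_V\otimes\pi_W$ of the product of their groups. It expresses the squared period over the group of $W$ through the ratio
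$$\mathcal L=\frac{L(\frac12,\pi_V\times\pi_W)}{L(1,\pi_V,\mathrm{Ad})\,L(1,\pi_W,\mathrm{Ad})}$$
and local integrals of matrix coefficients. For unitary groups it is a theorem [BLZZ], [BCZ]. At an unramified finite place, the local integral of the spherical vector is a constant multiple of the local factor of $\mathcal L$ [II], [Ha].

To apply the formula to Maass forms, one needs the same integral at the infinite places. The pair $\mathrm{SO}(2,2)\supset\mathrm{SO}(2,1)$ is the case of Watson's triple product formula [Wa], see also [BR]. For general linear groups the integral reduces to Stade's formula [St], see also [DF]. For groups of real rank one it follows from [KS] and [MØO]. In each case the answer is the archimedean factor of $\mathcal L$.

To our knowledge, the evaluation has remained open for orthogonal groups of higher rank, apart from low rank isomorphisms. The $p$-adic calculation rests on finite formulas for spherical functions, which are not available for $\mathrm O(p,q)$. We settle the problem for all ranks and signatures.

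### 1.1. Archimedean periods

Let $W\subset V$ be real quadratic, complex quadratic, or Hermitian spaces, and let $H$ be the isometry group of $W$. Let $\varphi^V_\lambda$ and $\varphi^W_\mu$ be the spherical functions of tempered spherical representations $\pi_V$ and $\pi_W$.

**Theorem 1.1** (Theorems 6.3 and 6.4). *There is a constant $C>0$, independent of $\lambda$ and $\mu$, such that*
$$\int_H\varphi^V_\lambda(h)\,\varphi^W_\mu(h)\,dh=C\,\frac{L(\frac12,\pi_V\times\pi_W)}{L(1,\pi_V,\mathrm{Ad})\,L(1,\pi_W,\mathrm{Ad})}.$$

Theorem 6.6 gives the exact value of the integral for a standard Haar measure.

**Example 1.2.** Put $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. For $\mathrm{SO}(r,r+1)\supset\mathrm{SO}(r,r)$ the integral is a constant times
$$\frac{\prod_{i,j}\Gamma_{\mathbb R}(\frac12\pm\lambda_i\pm\mu_j)}{\prod_i\Gamma_{\mathbb R}(1\pm2\lambda_i)\prod_{i<j}\Gamma_{\mathbb R}(1\pm\lambda_i\pm\lambda_j)\,\Gamma_{\mathbb R}(1\pm\mu_i\pm\mu_j)}.$$
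Here and below, $\pm$ in an argument means the product over all choices of signs.

**Remark 1.3.** In the Hermitian and complex cases spherical functions are determinants (see [BeK] for the former), which offers another line of attack. The real orthogonal case is the essential one. We do not treat non-spherical vectors.

### 1.2. Boundary dynamical Weyl group

For a split symmetric pair one has $\mathfrak g=\mathfrak k\oplus\mathfrak b$, so Verma modules are free of rank one over $U(\mathfrak k)$. Bodish and Kalmykov [BK] use this to make each simple reflection act on $\mathfrak k$-intertwiners. The resulting operators are beta functions, computed in the pair $\mathfrak{so}_2\subset\mathfrak{sl}_2$, and they satisfy dynamical braid relations.

A split Gan–Gross–Prasad pair also satisfies $\mathfrak g=\mathfrak h\oplus\mathfrak b$, for a suitable Borel subalgebra. So every Verma module has a unique $\mathfrak h$-invariant functional up to scale. It is the Taylor series of an explicit function $F_x$ on the open $H$-orbit in the flag variety, where $x=(\lambda,\mu)$.

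The rank one pair is now a split torus in $\mathrm{SL}_2$, which has the same complexification as $\mathfrak{so}_2\subset\mathfrak{sl}_2$. Simple reflections again act by beta functions, and the weight of $\mathfrak{so}_2$ is replaced by a combination of spectral parameters. We define this action analytically, in every signature, and borrow the name *boundary dynamical Weyl group* from [BK].

Let $Z(x)$ be the pairing of $F_x$ with the spherical vector. The period is a constant times $Z(x)Z(-x)$. Rank one integrals show that $Z$ has the same functional equations as a product of gamma functions $\Pi$.

**Theorem 1.4** (Theorem 6.1). *We have $Z(x)=\Pi(x)/\Pi(\rho)$.*

The functional equations alone do not imply this. We prove in addition that $Z$ has no zeros in a certain tube, and then apply Hadamard's theorem.

**Remark 1.5.** The factorization of the period and the use of rank one functional equations are familiar from the $p$-adic theory [KMS], [Sa], [SV]. Kernels such as $F_x$ are constructed for real groups in [F].

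### 1.3. Branching of spherical functions

**Theorem 1.6** (Theorem 6.6). *For imaginary $\lambda$, the restriction of $\varphi^V_\lambda$ to $H$ is the average of the functions $\varphi^W_\mu$ against Gustafson's Mellin–Barnes probability measure.*

Related product formulas are Neretin's matrix beta integrals [N] and, on the compact side, Rains's connection formulas for Koornwinder polynomials [R].

### 1.4. Structure of the paper

Section 2 fixes notation. In Section 3 we describe the open orbit and factor the period. Section 4 constructs the boundary dynamical Weyl group, first in rank one and then in general. Section 5 proves the non-vanishing of $Z$. The evaluations are in Section 6, and two technical lemmas are in Appendix A.

## 2. Lie theory notation

We use standard facts about spherical functions from [He1].

### 2.1. Forms and groups

Let $D=\mathbb R$ or $\mathbb C$, let $d=\dim_{\mathbb R}D$, and let $|\cdot|$ be the usual absolute value. Let $V=D^N$ carry a nondegenerate form $(-,-)$, linear in the first variable, which is symmetric or (for $D=\mathbb C$) Hermitian. Put $\varepsilon=1$ in the Hermitian case and $\varepsilon=0$ otherwise.

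We take the form to be diagonal with entries $\pm1$. Let $e$ be the last basis vector and $W=e^\perp$. Let $\langle-,-\rangle$ be the standard positive inner product. Then $(v,w)=\langle v,Jw\rangle$ for an involution $J$, which is antilinear in the complex symmetric case.

Let $G$ be the product of the full isometry groups of $V$ and $W$. The isometry group $H$ of $W$ embeds diagonally in $G$. Let $K\subset G$ be the subgroup preserving $\langle-,-\rangle$ in both factors, and let $K_H=K\cap H$.

Let $r$ be the Witt index of $W$. We assume $r\ge1$, since otherwise $H$ is compact and the period is constant. The Witt index of $V$ is $r$ or $r+1$. Let $n$ be the sum of the two indices and put $m=N-1-n$. The anisotropic kernels of $V$ and $W$ have dimensions $m$ and $m+1$, in some order.

### 2.2. Frames and principal series

A *frame* is a tuple $u=(u_1,\dots,u_n)$ such that $u_1,u_3,\dots$ is a basis of a maximal isotropic subspace of $V$, and $u_2,u_4,\dots$ is one for $W$. Put $U_k=\mathrm{span}(u_k,u_{k-2},\dots)$, using positive indices only.

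A *unit frame* satisfies $\langle u_k,u_l\rangle=2\delta_{kl}$ for $k\equiv l \pmod 2$. The unit frames form one $K$-orbit $\mathbb S$, with invariant probability measure $du$.

The half sum of the positive restricted roots of $G$ has coordinates
$$\rho_k=\tfrac d2(N-1-k)+\varepsilon,\qquad 1\le k\le n.$$
A function on frames has *weight* $x\in\mathbb C^n$ if:

- it is unchanged when an element of $U_{k-2}$ is added to $u_k$;
- it is multiplied by $|c|^{x_k-\rho_k}$ when $u_k$ is multiplied by $c\in D^\times$.

These functions form a spherical principal series. On functions of weight $-\rho$, such as products of functions of weights $x$ and $-x$, integration over $\mathbb S$ is $G$-invariant.

Let $\phi_x$ be the function of weight $x$ equal to $1$ on $\mathbb S$. Put $\lambda=(x_1,x_3,\dots)$ and $\mu=(x_2,x_4,\dots)$. The spherical function and the period are
$$\varphi_x(g)=\int_{\mathbb S}\phi_x(gu)\,du=\varphi^V_\lambda(g_1)\varphi^W_\mu(g_2),\qquad I(x)=\int_H\varphi_x(h)\,dh,$$
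where $g=(g_1,g_2)$.

**Remark 2.1.** Passing from $\mathrm O$ to $\mathrm{SO}$ changes the spherical function only for a split space of even dimension. In that case the spherical function of $\mathrm O$ is the mean of two spherical functions of $\mathrm{SO}$. These are conjugate under $K_H$, so they have the same period.

### 2.3. Weyl group and gamma factors

For $k\le n-2$, let $\sigma_k$ exchange $x_k$ and $x_{k+2}$. Let $\sigma_{n-1}$ and $\sigma_n$ change the signs of $x_{n-1}$ and $x_n$ respectively. They generate the group of signed permutations of $\lambda$ and of $\mu$, which contains $-1$.

**Notation 2.2.** Put $\gamma_a(t)=\Gamma\big(\frac{t+a}2\big)\Gamma\big(\frac{t+a+1-\varepsilon}2\big)$ and
$$\Pi(x)=\frac{\displaystyle\prod_{k<l,\ l-k\text{ odd}}\Gamma\Big(\frac d4+\frac{x_k\pm x_l}2\Big)}{\displaystyle\prod_{k<l,\ l-k\text{ even}}\Gamma\Big(\frac d2+\frac{x_k\pm x_l}2\Big)\prod_{n-k\text{ odd}}\gamma_{\rho_{n-1}}(x_k)}.$$
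We write $\|\cdot\|_\infty$ for the maximum norm.

## 3. The open orbit

### 3.1. Gram determinants

For a frame $u$, put $u_0=e$ and $E_k=\mathrm{span}(u_0,\dots,u_k)$, with $E_{-1}=0$. Define
$$f_k(u)=\big|\det\big((u_i,u_j)\big)_{0\le i,j\le k}\big|^{1/2},\qquad f_{-1}=f_0=1.$$
Call $u$ *regular* if no $f_k$ vanishes at $u$.

**Definition 3.1.** Put
$$F_x=f_n^{\,x_n-\rho_n}\prod_{k=1}^{n-1}f_k^{\,x_k-x_{k+1}-d/2},\qquad Z(x)=\int_{\mathbb S}F_x(u)\,du.$$

The function $F_x$ is $H$-invariant and has weight $x$. Also $F_\rho=1$.

Below, $E_k^\perp$ is taken in $V$, while $U_k^\perp$ is taken in $V$ for odd $k$ and in $W$ for even $k$.

**Lemma 3.2.** *Let $1\le k\le n+2$ and suppose $f_{k-2}(u)\ne0$. Then $U_{k-2}^\perp=U_{k-2}\oplus E_{k-2}^\perp$. If $k\le n$, let $u_k'$ be the component of $u_k$ in $E_{k-2}^\perp$. Then*
$$f_k=f_{k-2}\,|(u_k',u_{k-1})|.\tag{3.1}$$
*If also $f_{k-1}\neq0$, choose $e_{k-1}\in E_{k-1}\cap E_{k-2}^\perp$ with $|(e_{k-1},e_{k-1})|=1$. Then*
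$$f_k=f_{k-1}\,|(u_k',e_{k-1})|.\tag{3.2}$$

*Proof.* The space $E_{k-2}$ is nondegenerate and contains $U_{k-2}$. So the sum is direct and lies in $U_{k-2}^\perp$. Both sides have dimension $N-k+1+\dim U_{k-2}$.

Replacing $u_k$ by $u'_k$ does not change $f_k$. The vector $u_k'$ is isotropic and orthogonal to $E_{k-2}$, so expanding the Gram determinant along its last row and column gives (3.1). Finally, if $u_{k-1}\in c\,e_{k-1}+E_{k-2}$, then $f_{k-1}=|c|f_{k-2}$. This gives (3.2). ∎

Taking $k=n+1$ and $k=n+2$ shows that $E_{n-1}^\perp$ and $E_n^\perp$ are anisotropic for regular frames.

**Notation 3.3.** For a $J$-stable subspace $V'$, let $S(V')$ be the set of its isotropic vectors with $\langle u,u\rangle=2$, with the invariant probability measure.

Fix the vectors of a unit frame other than $u_k,u_{k+2},\dots$. Then $u_k$ is uniformly distributed on $S(V')$, where $V'=(U_{k-2}+JU_{k-2})^\perp$. By Lemma 3.2, projection along $U_{k-2}$ is an isometry $V'\to E_{k-2}^\perp$. We use it to identify the two spaces.

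**Proposition 3.4.** *Almost every unit frame is regular. There are a frame $\xi$ with all $f_k(\xi)=1$ and a constant $c_0>0$ such that*
$$\int_H\Phi(h\xi)\,dh=c_0\int_{\mathbb S}\Phi(u)\,du$$
*for every nonnegative or integrable function $\Phi$ of weight $-\rho$.*

*Proof.* For the first claim, by (3.2) and induction on $k$, it is enough to see that almost no element of $S(V')$ is orthogonal to a given anisotropic vector. The isotropic lines form a connected analytic manifold spanning $V'$, unless the form is symmetric and $\dim V'=2$. In the latter case there are two isotropic lines, and neither is orthogonal to an anisotropic vector.

By Lemma 3.2, the two flags of a regular frame contain a unique frame with $u_k\in E_{k-2}^\perp$ and $(u_k,u_{k-1})=1$ for all $k$. These normalized frames all have the same Gram matrix, and $f_k=1$ on them. By Witt's theorem they form one $H$-orbit $H\xi$. The stabilizer of $\xi$ is the isometry group of $E_n^\perp$, which is compact.

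Integration over $\mathbb S$ defines an $H$-invariant Radon measure on this orbit. Such a measure is unique up to a scalar. ∎

### 3.2. Factorization of the period

**Proposition 3.5.** *If $\|\mathrm{Re}\,\lambda\|_\infty+\|\mathrm{Re}\,\mu\|_\infty<d/2$, then $I(x)$ and $Z(\pm x)$ converge absolutely, and*
$$I(x)=c_0\,Z(x)Z(-x).$$

*Proof.* First let $x$ be real. Write $h\in K_H\exp(t)K_H$ with $t_1\ge\dots\ge t_r\ge0$. The Haar density is $O(e^{2\sum\rho_{2j}t_j})$. Harish-Chandra's estimate bounds $\varphi_x(h)$ by a polynomial in $t$ times
$$\exp\sum_j\big(\|\lambda\|_\infty+\|\mu\|_\infty-\rho_{2j-1}-\rho_{2j}\big)t_j.$$
Since $\rho_{2j-1}-\rho_{2j}=d/2$, the integral $I(x)$ is finite.

Proposition 3.4, applied to $F_x\phi_{-x}$, gives $\int_H\phi_{-x}(h\xi)\,dh=c_0Z(x)$. By the same proposition and Tonelli's theorem,
$$I(x)=c_0^{-1}\int_H\int_H\phi_x(hh'\xi)\,\phi_{-x}(h'\xi)\,dh'\,dh=c_0\,Z(-x)Z(x).$$
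Both factors are positive, hence both are finite. For complex $x$, the case of $\mathrm{Re}\,x$ gives absolute convergence, and we use Fubini's theorem instead. ∎

## 4. Boundary dynamical Weyl group

### 4.1. Boundary dynamical Weyl group: a torus in $\mathrm{SL}_2$

Let $\ell_1,\ell_2$ be independent linear forms on $D^2$. For $|\mathrm{Re}\,a|,|\mathrm{Re}\,b|<d/2$, put
$$M(a,b)=\int_{\|y\|=1}|\ell_1(y)|^{a-d/2}|\ell_2(y)|^{b-d/2}\,dy,\qquad \mathcal B(a,b)=\mathrm B\Big(\frac d4+\frac a2,\ \frac d4+\frac b2\Big),$$
where $\mathrm B$ is Euler's beta function.

**Lemma 4.1.** *We have*
$$\frac{M(a,b)}{\mathcal B(a,b)}=|\det(\ell_1,\ell_2)|^{a+b}\,\frac{M(-b,-a)}{\mathcal B(-b,-a)}.$$

*Proof.* The distribution $T_a(y)=|y|^{a-d/2}/\Gamma_{\mathbb R}(a+d/2)$ on $D$ has Fourier transform $T_{-a}$. In polar coordinates, $M(a,b)/\mathcal B(a,b)$ is a constant, independent of $a$ and $b$, times
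$$\int_{D^2}e^{-\pi\|y\|^2}\,T_a(\ell_1(y))\,T_b(\ell_2(y))\,dy.$$
Put $\Delta=\det(\ell_1,\ell_2)$ and $\eta^\circ=(-\eta_2,\eta_1)$. The inverse transpose of the map $(\ell_1,\ell_2)$ sends $\eta$ to $\Delta^{-1}(\ell_2(\eta^\circ),-\ell_1(\eta^\circ))$. Hence the Fourier transform of $T_a(\ell_1)T_b(\ell_2)$ is
$$|\Delta|^{a+b}\,T_{-b}(\ell_1(\eta^\circ))\,T_{-a}(\ell_2(\eta^\circ)).$$
The Gaussian is invariant under the Fourier transform and under $\eta\mapsto\eta^\circ$. The claim follows from Parseval's formula. ∎

**Remark 4.2.** This is the analytic form of the rank one operator in [BK, §7]. Let $p+q=j\in\mathbb Z_{\ge0}$. The embedding of Verma modules $M_{-j-2}\subset M_j$ is dual to the derivative of order $j+1$ on $\mathbb P^1$. That derivative sends $\ell_1^p\ell_2^q$ to $\pm\Delta^{j+1}\ell_1^{-q-1}\ell_2^{-p-1}$ times $p(p-1)\cdots(p-j)$. Up to normalization this coefficient is the polynomial found in [BK], with the weight of $\mathfrak{so}_2$ replaced by $p-q$.

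### 4.2. Boundary dynamical Weyl group: Witt index one

Let $V'$ be $J$-stable of Witt index one. Put $S=S(V')$ and $\rho'=\frac d2(\dim V'-2)+\varepsilon$.

**Lemma 4.3.** *Let $c\in V'$ satisfy $|(c,c)|=1$, and suppose $c^\perp$ is anisotropic. Then $\int_S|(u,c)|^{t-\rho'}du$ is an even function of $t$.*

*Proof.* Suppose the form is symmetric and $\dim V'=2$. Then $\rho'=0$, and $|(u,c)|$ takes two values on $S$, with equal probabilities and product $1$. The claim follows.

Otherwise the form is real or Hermitian, and $c^\perp$ is definite. There is an isometry $g$ of $V'$ such that $g^{-1}c$ spans a one-dimensional eigenspace of $J$. Then $|(u,g^{-1}c)|=1$ on $S$. So the integral is the spherical function with parameter $t$, evaluated at $g^{-1}$, and this is even in $t$. ∎

**Lemma 4.4.** *Let $a,b\in V'$ be orthogonal, with $|(a,a)|=1$ and $b\ne0$ isotropic. For $|\mathrm{Re}\,t|+|\mathrm{Re}\,s|<d/2$, the function*
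$$\frac{\gamma_{\rho'}(t)}{\Gamma(\frac d4+\frac{t\pm s}2)}\int_S|(u,a)|^{t-s-d/2}\,|(u,b)|^{s-\rho'+d/2}\,du$$
*is even in $t$.*

*Proof.* Write $\doteq$ for equality up to a factor independent of $t$. We may assume $b\in S$. Let $V_0=\{b,Jb\}^\perp$. Then $a\in a_0+Db$, where $a_0\in V_0$ is a unit vector.

The isotropic lines other than $Db$ are spanned by the vectors $u=Jb+2z+\tau b$ with $z\in V_0$. Here $\tau=-(z,z)$ if $\varepsilon=0$, and $\tau=-(z,z)+iv$ with $v\in\mathbb R$ if $\varepsilon=1$. In these coordinates
$$\tfrac12\langle u,u\rangle=(1+\|z\|^2)^2+v^2,\qquad |(u,b)|=2,\qquad |(u,a)|=2|z_1+\zeta|,$$
where $z_1=(z,a_0)$, the number $\zeta\in D$ is a constant, and $v$ is omitted if $\varepsilon=0$. In the noncompact picture of the principal series, the integral over $S$ is therefore
$$\doteq\ 2^t\int|z_1+\zeta|^{t-s-d/2}\big((1+\|z\|^2)^2+v^2\big)^{-(t+\rho')/2}\,dz\,dv.$$

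Use the formula
$$\int_{\mathbb R^j}(A+\|w\|^2)^{-\kappa}dw=\pi^{j/2}A^{j/2-\kappa}\,\frac{\Gamma(\kappa-j/2)}{\Gamma(\kappa)}$$
first for $v$, and then for the components of $z$ other than $z_1$. This produces the factor
$$\frac{\Gamma(\frac{t+\rho'-\varepsilon}2)}{\Gamma(\frac{t+\rho'}2)}\cdot\frac{\Gamma(t+\frac d2)}{\Gamma(t+\rho'-\varepsilon)}\ \doteq\ \frac{\Gamma(t+\frac d2)}{2^t\,\gamma_{\rho'}(t)},$$
where we used the duplication formula. What remains is
$$\int_D|z_1+\zeta|^{t-s-d/2}(1+|z_1|^2)^{-t-d/2}\,dz_1\ \doteq\ M(t-s,t+s),$$
for the forms $\ell_1=y_2+\zeta y_1$ and $\ell_2=y_1$.

So the function in the lemma is $\doteq M(t-s,t+s)/\mathcal B(t-s,t+s)$. Since $|\det(\ell_1,\ell_2)|=1$, it is even in $t$ by Lemma 4.1. ∎

### 4.3. Boundary dynamical Weyl group: $H\subset G$

**Definition 4.5.** Put
$$\mathcal B_k(x)=\mathcal B(x_k-x_{k+1},\,x_{k+1}-x_{k+2})\qquad(1\le k\le n-2),$$
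$$\mathcal B_{n-1}(x)=\frac{\Gamma(\frac d4+\frac{x_{n-1}\pm x_n}2)}{\gamma_{\rho_{n-1}}(x_{n-1})},\qquad \mathcal B_n(x)=1.$$
The *boundary dynamical simple reflections* are $A_k(x)=\mathcal B_k(\sigma_kx)/\mathcal B_k(x)$.

**Theorem 4.6.** *For $\|\mathrm{Re}\,x\|_\infty<d/4$ and $1\le k\le n$,*
$$Z(\sigma_kx)=A_k(x)Z(x),\qquad \Pi(\sigma_kx)=A_k(x)\Pi(x).$$
*In particular the $A_k$ satisfy the dynamical braid relations, and $Z/\Pi$ is even.*

*Proof.* The reflection $\sigma_k$ permutes the factors of $\Pi$ that do not occur in $\mathcal B_k$. This proves the second equation. For the first, we average $F_x$ over rank one fibres, which is allowed by Proposition 3.5.

*The case $k\le n-2$.* Orthogonal or unitary changes of the pair $(u_k,u_{k+2})$ preserve $\mathbb S$ and $du$. They fix every $f_j$ other than $f_k$ and $f_{k+1}$. Start from a regular frame, and let $w$ be the new $k$-th vector. By (3.1), the new values of $f_k$ and $f_{k+1}$ are $|\ell_1(w)|$ and $|\ell_2(w)|$, where
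$$\ell_1(w)=f_{k-2}\,(w',u_{k-1}),\qquad \ell_2(w)=f_{k-1}\,(w,u'_{k+1}),$$
and $w'$ is the component of $w$ in $E_{k-2}^\perp$.

These are linear forms on $U_{k+2}/U_{k-2}$. The basis $u_k,u'_{k+2}$ differs from $u_k,u_{k+2}$ by a unipotent matrix, and
$$|\ell_1(u_k)|=f_k,\qquad \ell_1(u'_{k+2})=0,\qquad |\ell_2(u'_{k+2})|=f_{k-1}f_{k+2}/f_k.$$
Hence $|\det(\ell_1,\ell_2)|=f_{k-1}f_{k+2}$.

Put $a=x_k-x_{k+1}$ and $b=x_{k+1}-x_{k+2}$. The reflection $\sigma_k$ replaces $(a,b)$ by $(-b,-a)$. It raises the exponents of $f_{k+2}$ and, if $k>1$, of $f_{k-1}$ by $a+b$, and it fixes the other exponents. So Lemma 4.1 says that the fibre average of $F_x/\mathcal B_k(x)$ is $\sigma_k$-invariant.

*The case $k=n$.* Fix $u_1,\dots,u_{n-1}$ and average over $u_n$. By (3.2), $f_n=f_{n-1}|(u_n',e_{n-1})|$. The total exponent of $f_{n-1}$ in $F_x$ becomes $x_{n-1}-\rho_{n-1}$, which does not involve $x_n$. The orthogonal complement of $e_{n-1}$ in $E_{n-2}^\perp$ is the anisotropic space $E_{n-1}^\perp$. Apply Lemma 4.3 with $t=x_n$ and $\rho'=\rho_n$.

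*The case $k=n-1$.* Fix $u_1,\dots,u_{n-2}$ and $u_n$, and average over $u_{n-1}$. The vectors $a=e_{n-2}$ and $b=u_n'$ lie in $E_{n-3}^\perp$ and satisfy the hypotheses of Lemma 4.4. By Lemma 3.2,
$$f_{n-1}=f_{n-2}\,|(u'_{n-1},a)|,\qquad f_n=f_{n-2}\,|(u'_{n-1},b)|.$$
The resulting power of $f_{n-2}$ in $F_x$ does not involve $x_{n-1}$. Apply Lemma 4.4 with $t=x_{n-1}$, $s=x_n$ and $\rho'=\rho_{n-1}$.

The last assertions follow because the $A_k$ are the coboundary of $\Pi$, and the $\sigma_k$ generate a group containing $-1$. ∎

## 5. Non-vanishing

Consider the cone and the convex open tube
$$\mathcal C=\{y\in\mathbb R^n: y_1\ge\dots\ge y_n\ge0\},\qquad \mathcal T=\{x: \|\mathrm{Re}\,x-y\|_\infty<\tfrac18\text{ for some }y\in\mathcal C\}.$$

Write $\mathrm{Re}\,x=y+b$ with $y\in\mathcal C$ and $\|b\|_\infty<\frac18$. The $f_k$ are bounded on $\mathbb S$, so $|F_x|\le e^{C|y|}F_b$ there. By Proposition 3.5, $Z$ is holomorphic on $\mathcal T$ and
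$$|Z(x)|\le Ce^{C|x|}.\tag{5.1}$$

### 5.1. Background on the Poisson transform

For $x\in\mathcal T$, define
$$\Psi_x(g)=\int_{\mathbb S}F_x(u)\,\phi_{-x}(g^{-1}u)\,du.$$
This is the Poisson transform of $F_x$. It is an $H$-invariant real analytic function on $G/K$, and an eigenfunction of every $G$-invariant differential operator. Its value at the base point is $Z(x)$.

We need the following consequence of the criterion of Kostant and Helgason.

**Theorem 5.1** ([Ko], [He2]). *For a connected semisimple group with finite centre, the Poisson transform*
$$F\mapsto\int_Ke^{-(x+\rho)H(g^{-1}k)}F(k)\,dk$$
*is injective on $L^1(K/M)$ if $\mathrm{Re}\langle x,\alpha\rangle/\langle\alpha,\alpha\rangle>-\frac12$ for all indivisible positive restricted roots $\alpha$. Here $H(\cdot)$ is the Iwasawa projection.*

The hypothesis holds on $\mathcal T$.

### 5.2. The spherical vector is a test vector

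The next lemma is a uniqueness statement for the Shintani functions of Murase and Sugano [MS].

**Lemma 5.2.** *Let $\Psi$ be an $H$-invariant real analytic function on $G/K$ which is an eigenfunction of all $G$-invariant differential operators. If $\Psi$ vanishes at the base point, then $\Psi=0$.*

*Proof.* Let $\mathfrak p$ and $\mathfrak p_H$ be the noncompact parts in the Cartan decompositions of $G$ and $H$. Let $\mathfrak q$ be the orthogonal complement of $\mathfrak p_H$ in $\mathfrak p$ for the trace form. Suppose $\Psi\ne0$. Let $P$ be the lowest nonzero homogeneous term of $\Psi$ in exponential coordinates on $\mathfrak p$. It has positive degree.

Take the lowest order terms in the equations satisfied by $\Psi$. Invariance under $H$ shows that $P$ is $K_H$-invariant and constant along $\mathfrak p_H$. So we may regard $P$ as a polynomial on $\mathfrak q$.

Let $Q$ be a homogeneous $K$-invariant polynomial of positive degree on $\mathfrak p$. There is an invariant differential operator with principal symbol $Q(\partial)$ at the base point. Its eigenvalue equation gives $Q(\partial)P=0$, that is, $(Q|_{\mathfrak q})(\partial)P=0$.

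By Lemma A.1, the complex conjugate $\overline P$ lies in the ideal generated by these $Q|_{\mathfrak q}$. Thus $\overline P(\partial)P=0$. This number is the squared Fischer norm of $P$, so $P=0$, a contradiction. ∎

**Proposition 5.3.** *The function $Z$ has no zeros in $\mathcal T$.*

*Proof.* If $Z(x)=0$, then $\Psi_x=0$ by Lemma 5.2. Suppose first that $\varepsilon=1$ or $m>0$. Then the flag manifold of $G$ is connected. Since $F_x$ is nonzero almost everywhere, this contradicts Theorem 5.1.

In the remaining case one of $V,W$ is a split quadratic space of even dimension, and the flag manifold has two components. Then $\Psi_x$ is a sum of two Poisson transforms for the identity component of $G$, with parameters $x$ and $\sigma_nx$. The first is nonzero by Theorem 5.1. (A two-dimensional split space contributes only an exponential on a flat factor.)

If no coordinate of $x$ is zero, the two summands have different eigenvalues, because the Weyl group of type $D$ contains only even sign changes. So they cannot cancel.

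Thus the zeros of $Z$ lie on the coordinate hyperplanes. A nonempty zero set has pure codimension one. It would therefore contain the intersection of $\mathcal T$ with one of these hyperplanes, and hence the point $0$. But $Z(0)>0$. ∎

## 6. Evaluation of the period

### 6.1. The Selberg-type integral

**Theorem 6.1.** *For $x\in\mathcal T$,*
$$\int_{\mathbb S}f_n^{\,x_n-\rho_n}\prod_{k=1}^{n-1}f_k^{\,x_k-x_{k+1}-d/2}\,du=\frac{\Pi(x)}{\Pi(\rho)}.$$

*Proof.* On $\mathcal T$, every gamma function in $\Pi$ has an argument with real part at least $\frac18$. So $\Theta=Z/\Pi$ is holomorphic on $\mathcal T$. It has no zeros by Proposition 5.3, and it is even near $i\mathbb R^n$ by Theorem 4.6. By (5.1) and Stirling's formula, $|\Theta(x)|\le Ce^{C|x|^{3/2}}$.

Lemma A.2 shows that $\Theta$ is constant. The constant is fixed by $\rho\in\mathcal C$ and $Z(\rho)=1$. ∎

**Example 6.2.** Take real signatures $(2,3)$ and $(2,2)$, so that $\rho=(\frac32,1,\frac12,0)$. Let $x=\rho+(2,2,0,0)$. The left side is the mean of $(u_1,u_2)^2$, which is $\frac12+\frac13$. The right side is $\frac{15}8\big/\frac94=\frac56$.

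**Theorem 6.3.** *There is a constant $C_1>0$ such that*
$$I(x)=C_1\,\Pi(x)\Pi(-x)$$
*whenever $\|\mathrm{Re}\,\lambda\|_\infty+\|\mathrm{Re}\,\mu\|_\infty<d/2$.*

*Proof.* Near $i\mathbb R^n$ this follows from Proposition 3.5 and Theorem 6.1. Both sides are holomorphic on the stated domain. ∎

### 6.2. Comparison with $L$-factors

Let $\tau_j$ be the Langlands parameter of the trivial representation of the group of an anisotropic space of dimension $j$. If $V$ has anisotropic kernel of dimension $j$, the parameter of $\pi_V$ is
$$\tau_j\oplus\bigoplus_i\big(|\cdot|^{\lambda_i}\oplus|\cdot|^{-\lambda_i}\big),$$
and similarly for $W$. In the Hermitian case we mean the base change to $\mathbb C$. The adjoint representation is $\mathrm{Sym}^2$ for odd orthogonal groups, $\Lambda^2$ for even ones, and $\mathrm{As}^{(-1)^{j}}$ for unitary groups [GGP].

**Theorem 6.4.** *The local ratio $\mathcal L$ is a positive constant times $\Pi(x)\Pi(-x)$.*

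*Proof.* Write $\approx$ for equality up to a constant and the exponential of a linear function of $x$. Both sides are even in $x$, so it suffices to prove $\approx$.

We have $L(s,|\cdot|^t)\approx\Gamma(\frac{ds+t}2)$. Taking $s=\frac12$ and $s=1$ matches all factors that involve two coordinates of $x$.

Now let $t$ be one coordinate, belonging to a space whose anisotropic kernel has dimension $j$. Let $j'$ be the corresponding dimension for the other space. Put $T_j(t)=L(\frac12,\tau_j\otimes|\cdot|^t)$. Then $t$ contributes $T_{j'}(\pm t)$ to the numerator of $\mathcal L$. We check that it contributes $T_{j+1}(\pm t)$ to the denominator.

- *Real symmetric case.* Here $T_j(t)\approx\prod\Gamma(t+c)$, over the positive terms $c$ of the sequence $\frac{j-1}2,\frac{j-3}2,\dots$. The adjoint factor is $L(1,\tau_j\otimes|\cdot|^t)$, multiplied for odd $j$ by $\Gamma_{\mathbb R}(1+2t)\approx\Gamma(t+\frac12)$. This is $\approx T_{j+1}(t)$.
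- *Hermitian case.* Here $T_j(t)\approx\prod_{i=1}^j\Gamma\big(\frac{t+1}2+|\frac{j+1}2-i|\big)$. The adjoint factor is $L(1,\tau_j\otimes|\cdot|^t)$, multiplied by $\Gamma_{\mathbb R}(1+t)$ for even $j$ and by $\Gamma_{\mathbb R}(2+t)$ for odd $j$. This is again $\approx T_{j+1}(t)$.
- *Complex symmetric case.* Here $j\le1$ and $T_0=T_1=1$. The adjoint factor is $1$ for $j=0$ and $\approx\Gamma(1+t)$ for $j=1$. We set $T_2(t)=\Gamma(1+t)$.

If $t=x_k$ with $n-k$ even, then $j=m$ and $j'=m+1$, so the two contributions cancel. If $n-k$ is odd, then $j=m+1$ and $j'=m$. The quotient $T_{m+2}(t)/T_m(t)$ is $\approx\Gamma(t+\frac{m+1}2)$, $\Gamma(\frac{t+m+2}2)^2$ or $\Gamma(t+1)$ in the three cases. Each of these is $\approx\gamma_{\rho_{n-1}}(t)$. ∎

Theorems 6.3 and 6.4 prove Theorem 1.1.

### 6.3. Branching and the constant

On $i\mathbb R^r$, put $d^*\mu=d\mu/(2^r\,r!\,(4\pi i)^r)$ and
$$\mathrm{Pl}(\mu)=\prod_{i<j}\frac{\Gamma(\frac d2+\frac{\pm\mu_i\pm\mu_j}2)}{\Gamma(\frac{\pm\mu_i\pm\mu_j}2)}\prod_j\frac{\gamma_{\rho_{2r}}(\pm\mu_j)}{\Gamma(\pm\mu_j)}.$$
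By the Gindikin–Karpelevich formula, this is the spherical Plancherel density of $H$ up to a constant. We normalize $dh$ so that spherical inversion holds with the measure $\mathrm{Pl}(\mu)\,d^*\mu$.

**Theorem 6.5** (Gustafson [G]). *If $a_1,\dots,a_{2r+2}$ have positive real parts, then*
$$\omega_a=\frac{\Gamma(\sum_ia_i)}{\prod_{i<j}\Gamma(a_i+a_j)}\cdot\frac{\prod_{i,j}\Gamma(a_i\pm\frac{\mu_j}2)}{\prod_{i<j}\Gamma(\frac{\pm\mu_i\pm\mu_j}2)\prod_j\Gamma(\pm\mu_j)}\,d^*\mu$$
*is integrable on $i\mathbb R^r$, with total mass $1$.*

By dominated convergence, one of the $a_i$ may also be $0$.

Define the list $a(\lambda)$ and a number $\beta$ as follows.

- If $n$ is odd, $a(\lambda)$ consists of the $2r+2$ numbers $\frac d4+\frac{\lambda_i}2$ and $\frac d4-\frac{\lambda_i}2$, and $\beta=\frac d2$.
- If $n$ is even, there are $2r$ such numbers. We add $\frac{\rho_n}2$ and $\frac{\rho_n+1-\varepsilon}2$, and put $\beta=\rho_n+\frac{1-\varepsilon}2$.

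**Theorem 6.6.** *For imaginary $\lambda$ and $h\in H$,*
$$\varphi^V_\lambda(h)=\int_{i\mathbb R^r}\varphi^W_\mu(h)\,\omega_{a(\lambda)}.$$
*For the Haar measure above, the constant in Theorem 6.3 is*
$$C_1=\frac{\Gamma(\beta+rd/2)}{\Gamma(\beta)\,\Gamma(d/2)^r}.$$

*Proof.* The function $\varphi^V_\lambda|_H$ is continuous. It is square integrable by the estimate in the proof of Proposition 3.5. Its spherical transform is $\mu\mapsto I(x)$.

For $a=a(\lambda)$, the product $\prod_{i<j}\Gamma(a_i+a_j)$ equals the part of the denominator of $\Pi(x)\Pi(-x)$ that involves $\lambda$, multiplied by $\Gamma(\beta)\Gamma(d/2)^r$. Also $\sum a_i=\beta+rd/2$. Comparing the remaining factors gives
$$\Pi(x)\Pi(-x)\,\mathrm{Pl}(\mu)\,d^*\mu=\frac{\Gamma(\beta)\Gamma(d/2)^r}{\Gamma(\beta+rd/2)}\ \omega_{a(\lambda)}.$$
This measure is integrable, so the inversion formula holds at every point of $H$. Evaluating it at $h=1$ determines $C_1$, and the branching formula follows. ∎

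## Appendix A. Technical lemmas

**Lemma A.1.** *The restrictions to $\mathfrak q$ of the $K$-invariant polynomials on $\mathfrak p$ generate $\mathbb C[\mathfrak q]^{K_H}$.*

*Proof.* Write $\mathfrak p=\mathfrak p_V\oplus\mathfrak p_W$. For $y\in\mathfrak p_V$, let $y_W$ be its compression to $W$. The operator $y$ is self-adjoint and $\langle ye,e\rangle=0$, so $v=ye$ lies in $W$. We have $\mathfrak q=\{(y,-y_W)\}$, and we use $(y_W,v)$ as coordinates on it.

We claim that the $K_H$-invariants are generated by $\mathrm{tr}\,y_W^k$ and $\langle y_W^kv,v\rangle$. This follows from the first fundamental theorem for matrices and vectors [P].

- In the complex symmetric case, $(y_W,v)$ is $i$ times a real skew matrix and a real vector, acted on by $\mathrm O(N-1)$.
- In the other cases, $y_W$ is given by a rectangular block $A$, and $v$ lies in the target of $A$. The invariants of the compact factor acting on the source are polynomials in $AA^*$ and $v$. The invariants of the other factor are then generated by $\mathrm{tr}(AA^*)^k$ and $v^*(AA^*)^kv$.

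The coefficients of $\det(t-y)$ and $\det(t-y_W)$ are restrictions of $K$-invariant polynomials. The latter generate the traces. Expanding
$$\frac{\det(t-y)}{\det(t-y_W)}=t-\langle(t-y_W)^{-1}v,v\rangle$$
in powers of $t^{-1}$ gives the remaining generators. ∎

**Lemma A.2.** *Let $\Theta$ be holomorphic and nowhere zero on $\mathcal T$, with $|\Theta(x)|\le Ce^{C|x|^{3/2}}$. Suppose $\Theta(-x)=\Theta(x)$ for $\|\mathrm{Re}\,x\|_\infty<\frac18$. Then $\Theta$ is constant.*

*Proof.* Fix $z\in i\mathbb R^n$ and $y\in\mathcal C$. Put $\theta(t)=\Theta(z+ty)$ for $\mathrm{Re}\,t\ge0$, and $\theta(t)=\Theta(-z-ty)$ for $\mathrm{Re}\,t\le0$. The two expressions agree near the imaginary axis. So $\theta$ is entire, has no zeros, and has order less than $2$. By Hadamard's theorem, $\log\theta$ is affine.

Since $\mathcal T$ is convex, $\log\Theta$ is defined on it. We have shown that $\partial_y^2\log\Theta(z)=0$ for all $y\in\mathcal C$. The cone has nonempty interior, so the Hessian of $\log\Theta$ vanishes on $i\mathbb R^n$, and hence on $\mathcal T$. Thus $\Theta$ is the exponential of an affine function. Being even, it is constant. ∎
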